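\documentclass[12pt, reqno]{amsart}
\usepackage{amssymb}
\usepackage[colorlinks]{hyperref}
\allowdisplaybreaks

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{{\mathbb R}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\M}{{\mathcal M}}
\newcommand{\N}{{\mathcal N}}
\newcommand{\PP}{{\mathcal P}}

\begin{document}

\title[Maximal ergodic inequalities near $L_1$]
{The $L\log\log L$ threshold in the noncommutative Stein maximal ergodic theorem}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
Let $T$ be a symmetric Markov operator on a semifinite von Neumann algebra. We prove a maximal inequality for the powers $T^nf$, and the bilateral almost uniform convergence of $T^{2n}f$, for $f$ in $L\log\log L\,(\log\log\log\log L)^2$. Both fail for every Orlicz function which is $o(t\log\log t)$. Even on a probability space, the best sufficient condition known to us was Rota's $L\log L$. We also prove the ergodic theorem for spherical averages of free group actions in $L(\log\log L)^{2+\varepsilon}$. The main step is a weak type $(1,1)$ estimate along sequences with $n_{k+1}\geq(1+1/L)n_k$. Its constant is of order $\log L$ for the maximal function, which is optimal, and $\sqrt{\log L}$ for the square function.
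\end{abstract}

\maketitle

\section{Introduction}

Maximal ergodic inequalities on noncommutative $L_p$-spaces rest largely on Yeadon's weak type $(1,1)$ inequality for Ces\`aro means \cite{Y} and on the interpolation theory of Junge and Xu \cite{JX}. For $p>1$ many other averages can be reached from these results. At $p=1$ much less is available. Hong and Xu \cite{HX} proved a weak type $(1,1)$ estimate for the square function of lacunary ball averages on $\R^d$, and derived maximal ergodic inequalities from it. They compare the averages with a dyadic martingale and use the noncommutative Calder\'on-Zygmund decomposition of Parcet \cite{P}.

The present paper concerns the same endpoint questions in two basic situations where there is no doubling geometry on which to build that decomposition.

The first is that of the powers of a symmetric Markov operator $T$. On a probability space, Stein \cite{S} proved that $T^{2n}f$ converges almost everywhere for $f\in L_p$, $p>1$. Rota's martingale argument \cite{R} extends this to $L\log L$, and Ornstein \cite{O} found a counterexample in $L_1$. The second is that of the spherical averages of a free group action. Here the $L_p$ theorem is due to Nevo and Stein \cite{NS}, the $L\log L$ theorem to Bufetov \cite{B}, and the counterexample in $L_1$ to Tao \cite{T}. The noncommutative $L_p$ theorems were obtained in \cite{JX} and \cite{AD}, and the extrapolation method of Hu \cite{H} leads to spaces such as $L\log^2L$. As far as we know, no general positive result below $L\log L$ was available in either situation, even for commutative algebras. We show that $L\log L$ is far from the true endpoint.

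\vskip 2mm

We need a few definitions; further details are in Section 2. Let $\M$ be a von Neumann algebra with a normal semifinite faithful trace $\tau$. A \emph{Markov operator} is a normal, unital, positive and trace preserving linear map $T:\M\to\M$. Complete positivity is not assumed. We call $T$ \emph{symmetric} if it is self-adjoint on $L_2(\M)$. A sequence $x_n$ converges to $x$ \emph{bilaterally almost uniformly} (b.a.u.) if for every $\varepsilon>0$ there is a projection $q$ with $\tau(1-q)<\varepsilon$ and $\|q(x_n-x)q\|_\infty\to0$. On a probability space this is almost everywhere convergence. Put
$$\ell_1(t)=\log(e+t),\qquad \ell_{j+1}=\ell_1\circ\ell_j,\qquad \Phi_\beta(t)=t\,\ell_2(t)^\beta\,\ell_4(t)^2 .$$
Our main theorem locates the endpoint up to the factor $\ell_4^2$.

\begin{thm}\label{main}
There is an absolute constant $C$ for which the following hold.
\begin{itemize}
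\item[(i)] Let $T$ be a symmetric Markov operator on $\M$, and suppose that $\tau(\Phi_1(|f|))<\infty$. For every $\lambda>0$ there is a projection $q\in\M$ with
$$\sup_{n\geq1}\|q\,T^n(f)\,q\|_\infty\leq\lambda\qquad\mbox{and}\qquad\tau(1-q)\leq C\,\tau\big(\Phi_1(|f|/\lambda)\big).$$
Moreover, $T^{2n}f$ converges b.a.u.
\item[(ii)] Let $\Psi$ be a Young function with $\Psi(t)=o(t\log\log t)$ as $t\to\infty$. There are a probability space, a symmetric Markov operator $T$ on it and a nonnegative $f$ with $\int\Psi(f)<\infty$, such that $\sup_nT^{2n}f=\infty$ almost everywhere.
\end{itemize}
\end{thm}

In particular, the individual ergodic theorem holds in $L(\log\log L)^\alpha$ for $\alpha>1$ and fails for $\alpha<1$.

Part (i) is deduced from an estimate on $L_1$ itself. For a finite sequence $(x_k)$, let $\|(x_k)\|_{L_{1,\infty}(\M;\ell_2^{rc})}$ be the infimum of
$$\Big\|\Big(\sum_k|y_k|^2\Big)^{\frac12}\Big\|_{1,\infty}+\Big\|\Big(\sum_k|z_k^*|^2\Big)^{\frac12}\Big\|_{1,\infty}$$
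over all decompositions $x_k=y_k+z_k$. An estimate for an infinite sequence means a uniform estimate for its finite sections.

\begin{thm}\label{weak}
Let $T$ be a symmetric Markov operator on $\M$ and $L\geq1$. Let $(n_k)$ be positive integers with $n_{k+1}\geq(1+1/L)n_k$, and let $f\in L_1(\M)$. Then, with an absolute constant $C$:
\begin{itemize}
\item[(i)] for every $\lambda>0$ there is a projection $q\in\M$ with
$$\sup_k\|q\,T^{n_k}(f)\,q\|_\infty\leq\lambda\qquad\mbox{and}\qquad\lambda\tau(1-q)\leq C\log(2L)\|f\|_1;$$
\item[(ii)] $\big\|(T^{2n_k}f-T^{2n_{k+1}}f)_k\big\|_{L_{1,\infty}(\M;\ell_2^{rc})}\leq C\sqrt{\log(2L)}\,\|f\|_1$.
\end{itemize}
The order $\log(2L)$ in \emph{(i)} is optimal, already for finite reversible Markov chains.
\end{thm}

For $n_k=2^k$, these are the counterparts for every symmetric Markov operator of the two corollaries of the main theorem in \cite{HX}, and the constants are absolute.

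Next, let $\pi$ be an action of a nonabelian free group of finite rank on $\M$ by trace preserving automorphisms. Denote by $\sigma_n$ the average of $\pi(w)$ over the reduced words $w$ of length $n$.

\begin{thm}\label{free}
Suppose that $\tau(\Phi_2(|f|))<\infty$. For every $\lambda>0$ there is a projection $q\in\M$ with
$$\sup_{n\geq1}\|q\,\sigma_n(f)\,q\|_\infty\leq\lambda\qquad\mbox{and}\qquad\tau(1-q)\leq C\,\tau\big(\Phi_2(|f|/\lambda)\big),$$
where $C$ depends only on the rank. Moreover, $\sigma_{2n}f$ converges b.a.u.
\end{thm}

Theorem \ref{weak} also gives information on the averages studied in \cite{HX}. Let $\N=L_\infty(\R^d)\overline\otimes\M$ with its tensor trace $\varphi$, and let $M_r$ be the average over the centered Euclidean ball of radius $r$.

\begin{cor}\label{ball}
For $f\in L_1(\N)$ and $\lambda>0$ there is a projection $q\in\N$ with
$$\sup_{r>0}\|q\,M_r(f)\,q\|_\infty\leq\lambda\qquad\mbox{and}\qquad\lambda\varphi(1-q)\leq C\sqrt d\,\log(2d)\|f\|_1,$$
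where $C$ is absolute. For the heat semigroup $(e^{t\Delta})_{t>0}$ in place of $(M_r)$, the factor $\sqrt d$ can be omitted.
\end{cor}

\begin{remark}
(i) Mei \cite{M} proved the inequality for $(M_r)$ with a constant depending on $d$. The comparison of Stein and Str\"omberg \cite{SSt}, together with Yeadon's theorem, gives $O(d)$. The scalar case of Corollary \ref{ball} is due to Spector and Stockdale \cite{SS}, who use partial balayage. See also \cite{Leb} for scalar Euclidean results, including a dimension-free inequality under an integrability condition slightly stronger than $L_1$.

(ii) We do not know whether the factor $\ell_4^2$ can be removed from Theorem \ref{main}, or whether $\Phi_2$ can be replaced by $\Phi_1$ in Theorem \ref{free}.
\end{remark}

Here is the idea of the proof. For positive $f$ consider $A_t=1+T^{2t}f$. The quantity $\tau(\log A_t)$ increases with $t$ and is at most $\|f\|_1$. Its increments take over the role of the masses of the bad cubes in a Calder\'on-Zygmund decomposition. We show that they control a one-sided distance $\delta(A_s,A_t)$, which measures in $L_2$ the failure of the inequality $A_s\leq A_t$. This distance satisfies a triangle inequality and admits common majorants. It can therefore be used for chaining, although no maximal function exists as an operator.

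Treating each scale of the chain separately would give $\log^2L$. The optimal $\log L$ comes from Proposition \ref{energy}~(iii), where a nonlinear iteration bounds all scales by a single increment. Finally, for the part of $f$ of size at most $2^r$, polynomial interpolation in the time variable reduces the set of all times to a sequence with $L$ of order $r^2$. This produces the double logarithm.

Section 2 recalls the known results that we use. Theorem \ref{weak} and Corollary \ref{ball} are proved in Section 3, Theorem \ref{main}~(i) in Section 4, and Theorem \ref{free} in Section 5. Section 6 contains the example which gives both optimality statements.

\section{Preliminaries}

\subsection{Noncommutative $L_p$ spaces}
We use the standard theory of $\tau$-measurable operators \cite{FK}. Thus $\|x\|_p=\tau(|x|^p)^{1/p}$ and $\|x\|_{1,\infty}=\sup_{\lambda>0}\lambda\tau(\chi_{(\lambda,\infty)}(|x|))$. For self-adjoint $x\in\M$,
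\begin{equation}\label{plus}
\|x_+\|_2=\sup\{\tau(xy):\ y\in L_1(\M)\cap\M,\ y\geq0,\ \|y\|_2\leq1\}.
\end{equation}
Hence $x\mapsto\|x_+\|_2\in[0,\infty]$ is increasing and convex. If $\psi$ is continuous, increasing and concave on $[0,\infty)$ with $\psi(0)=0$, then
\begin{equation}\label{rot}
\tau\Big(\psi\Big(\sum_ix_i\Big)\Big)\leq\sum_i\tau(\psi(x_i))
\end{equation}
for finitely many positive $x_i$; see \cite[Proposition 4.6]{FK}. If $x\geq0$ and $p_1,\dots,p_n$ are orthogonal projections with sum $p$, the Cauchy-Schwarz inequality gives
\begin{equation}\label{pinch}
pxp\leq n\sum_jp_jxp_j .
\end{equation}
Cadilhac's Khintchine inequality \cite{C}, in the form used in \cite{HX}, says that for a Rademacher sequence $(\varepsilon_k)$ on a probability space $\Omega$ and a finite sequence $(x_k)$,
\begin{equation}\label{khin}
\Big\|\sum_k\varepsilon_k\otimes x_k\Big\|_{L_{1,\infty}(L_\infty(\Omega)\overline\otimes\M)}\simeq\|(x_k)\|_{L_{1,\infty}(\M;\ell_2^{rc})}.
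\end{equation}

\subsection{Markov operators}
A Markov operator $S$ is a contraction on every $L_p(\M)$, and its trace adjoint $S^*$ is again a Markov operator. For positive invertible $A\in\M$, the Jensen inequality for unital positive maps \cite{Ch} gives
\begin{equation}\label{choi}
(SA)^{-1}\leq S(A^{-1})\qquad\mbox{and}\qquad S(\log A)\leq\log(SA).
\end{equation}

\begin{lem}[\cite{Y}]\label{yeadon}
Let $S$ be a Markov operator and $0\leq f\in L_1(\M)$. There is a projection $q$ with $\tau(1-q)\leq\|f\|_1$ and $q\big(\frac1n\sum_{k=0}^{n-1}S^kf\big)q\leq1$ for all $n\geq1$.
\end{lem}

\subsection{General notations}
We write $X\lesssim Y$ if $X\leq CY$. The constant is absolute unless a dependence is indicated. A family $(S_i)$ of positive maps is of \emph{weak type $(1,1)$ with constant $C$} if for all $0\leq f\in L_1(\M)$ and $\lambda>0$ there is a projection $q$ with $qS_i(f)q\leq\lambda$ for all $i$ and $\lambda\tau(1-q)\leq C\|f\|_1$.

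Every $f$ can be written as $f_1-f_2+i(f_3-f_4)$ with positive $f_j$ whose singular numbers satisfy $\mu_{2t}(f_j)\leq\mu_t(f)$. Also $\Phi_\beta(2t)\lesssim\Phi_\beta(t)$ for $\beta=1,2$. It therefore suffices to prove our inequalities for positive $f$. In the maximal inequalities we may take $\lambda=1$ and prove the uniform bound with a constant in place of $1$.

When $L$ is a power of $2$, we put
$$\Lambda_L=\{j2^i:\ 1\leq j\leq2L,\ i\geq0\}.$$
If $N$ is a power of $2$, then $\Lambda_L\cap[N,2N)$ is an arithmetic progression of step $\max(1,N/L)$. Consecutive elements of $\Lambda_L$ have ratio at least $1+1/(2L)$.

\section{Weak type $(1,1)$ estimates}

\subsection{A one-sided distance}
For positive invertible $A,B\in\M$ define
\begin{equation}\label{delta}
\delta(A,B)=\big\|(1-A^{-\frac12}BA^{-\frac12})_+\big\|_2=\big\|(1-B^{\frac12}A^{-1}B^{\frac12})_+\big\|_2 .
\end{equation}
The two expressions agree because $zz^*$ and $z^*z$ are unitarily equivalent for $z=A^{-1/2}B^{1/2}$. Clearly $\delta(A,B)=0$ if and only if $A\leq B$. The value of $\delta$ does not change if both arguments are multiplied by the same positive scalar, or moved by the same trace preserving automorphism.

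\begin{lem}\label{dist}
For positive invertible elements of $\M$ the following hold.
\begin{itemize}
\item[(i)] $\delta(A,B)$ is increasing in $A$, and decreasing and convex in $B$.
\item[(ii)] $\delta(A,C)\leq\delta(A,B)+\delta(B,C)$.
\item[(iii)] Given $A_1,\dots,A_n$ and $B$, there is $A$ with $A\geq A_i$ for all $i$ and $\delta(A,B)^2\leq\sum_i\delta(A_i,B)^2$.
\item[(iv)] There is a projection $p$ with $pAp\leq2pBp$ and $\tau(1-p)\leq4\delta(A,B)^2$.
\end{itemize}
\end{lem}

\begin{proof}
(i) follows from \eqref{plus} and the two formulas in \eqref{delta}.

(ii) Let $E=(1-A^{-1/2}BA^{-1/2})_+$. Then $1-E$ is a positive invertible contraction. Put $b=(1-E)^{1/2}A^{1/2}$, so that $b^*b\leq B$, and let $G=(1-(b^*)^{-1}Cb^{-1})_+$. The polar decomposition of $b$ and (i) give $\|G\|_2=\delta(b^*b,C)\leq\delta(B,C)$. Since $C\geq b^*(1-G)b$,
$$1-A^{-\frac12}CA^{-\frac12}\leq E+(1-E)^{\frac12}G(1-E)^{\frac12}.$$
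By \eqref{plus}, $\delta(A,C)\leq\|E\|_2+\|G\|_2$.

(iii) Let $G_i=(B^{-1/2}A_iB^{-1/2}-1)_+$, $G=(\sum_iG_i^2)^{1/2}$ and $A=B^{1/2}(1+G)B^{1/2}$. The square root is operator monotone, so $G\geq G_i$ and $A\geq A_i$. With $\psi(y)=y(1+\sqrt y)^{-2}$ we have
$$\delta(A_i,B)^2=\tau(\psi(G_i^2))\qquad\mbox{and}\qquad\delta(A,B)^2=\tau(\psi(G^2)).$$
The derivative $\psi'(y)=(1+\sqrt y)^{-3}$ is positive and decreasing, so \eqref{rot} applies.

(iv) Let $X=B^{-1/2}AB^{-1/2}$ and $e=\chi_{(2,\infty)}(X)$. Then $\tau(e)\leq4\delta(A,B)^2$. Let $1-p$ be the range projection of $B^{1/2}e$. We have $\tau(1-p)=\tau(e)$ and $eB^{1/2}p=0$. Hence
$$pAp=pB^{\frac12}X(1-e)B^{\frac12}p\leq2pBp.\qedhere$$
\end{proof}

\begin{lem}\label{chain}
Let $V_0,\dots,V_m$ be disjoint finite sets with $V_m=\{*\}$, and let $v\mapsto v'$ map $V_j$ onto $V_{j+1}$ for $j<m$. Attach a positive invertible $A_v\in\M$ to every $v$. Then there is $A$ with $A\geq A_v$ for all $v\in V_0$ and
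$$\delta(A,A_*)\leq\sum_{j<m}\Big(\sum_{v\in V_j}\delta(A_v,A_{v'})^2\Big)^{\frac12}.$$
\end{lem}

\begin{proof}
Put $B_v=A_v$ for $v\in V_0$. Suppose that $B_v$ has been defined on $V_j$, and let $w\in V_{j+1}$. By Lemma \ref{dist}~(iii) and (ii), there is a common majorant $B_w$ of the $B_v$ with $v'=w$ such that
$$\delta(B_w,A_w)^2\leq\sum_{v:\,v'=w}\big(\delta(B_v,A_v)+\delta(A_v,A_w)\big)^2.$$
By Minkowski's inequality, the quantity $(\sum_{v\in V_j}\delta(B_v,A_v)^2)^{1/2}$ grows by at most $(\sum_{v\in V_j}\delta(A_v,A_{v'})^2)^{1/2}$ when $j$ is replaced by $j+1$. It vanishes for $j=0$. Take $A=B_*$.
\end{proof}

\subsection{Energy estimates}
Let $\PP$ be the set of positive invertible $A\in\M$ with $A-1\in L_1(\M)$. This set is convex, and it is stable under inversion and under Markov operators. For $A,B\in\PP$ put $X=B^{-1/2}AB^{-1/2}\in\PP$ and
$$H(A)=\tau(\log A),\qquad D(A,B)=\tau(X-1-\log X)\geq0.$$
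Thus $H$ is the logarithm of the Fuglede-Kadison determinant, and it is increasing in $A$. For matrices, $D$ is the familiar log-determinant divergence. We have
\begin{equation}\label{D}
D(A,B)=\tau(B^{-1}A-1)+H(B)-H(A).
\end{equation}
Indeed, let $A_s=B+s(A-B)$. The formula $\log a=\int_0^\infty((1+u)^{-1}-(a+u)^{-1})\,du$ shows that $H(A_s)$ and $H(B^{-1/2}A_sB^{-1/2})$ have the same derivative $\tau(A_s^{-1}(A-B))$. So $H(X)=H(A)-H(B)$, which is \eqref{D}. Since $(1-1/x)^2\leq(\log x)^2\leq2(x-1-\log x)$ for $x\geq1$, we also have
\begin{equation}\label{dD}
\delta(A,B)^2\leq2D(A,B).
\end{equation}

\begin{prop}\label{energy}
Let $S$ be a Markov operator and $W=S^*S$. For $A\in\PP$ put $\mathcal E(A)=H(SA)-H(A)$. Then $\mathcal E(A)\geq0$, and
\begin{itemize}
\item[(i)] $D(A,WA)\leq H(WA)-H(A)$;
\item[(ii)] $\delta(A,WA)^2\leq2\,\mathcal E(A)$;
\item[(iii)] $\sum_{i\geq0}2^{-i}\,\delta(A,W^{2^i}A)^2\leq16\,\mathcal E(A)$.
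\end{itemize}
\end{prop}

\begin{proof}
The inequality $\mathcal E\geq0$ follows from \eqref{choi}. Define
$$\Theta(A)=\big(S^*((SA)^{-1})\big)^{-1}\in\PP.$$
This map also underlies the operator version of Sinkhorn's scaling algorithm; compare \cite{G}. By \eqref{choi}, $\Theta(A)\leq WA$. Since $S$ and $S^*$ are unital and trace preserving,
\begin{equation}\label{dual}
\tau\big(\Theta(A)^{-1}B-1\big)=\tau\big((SA)^{-1}SB-1\big),\qquad B\in\PP.
\end{equation}

Take first $B=A$. Then $\tau(\Theta(A)^{-1}A-1)=0$, and hence $\tau((WA)^{-1}A-1)\leq0$. By \eqref{D}, this gives (i) and also
$$D(A,\Theta(A))=H(\Theta(A))-H(A).$$
Next take $B=\Theta(A)$. The left side of \eqref{dual} vanishes, so
$$0\leq D(S\Theta(A),SA)=H(SA)-H(S\Theta(A)).$$
Adding the last two displays and using \eqref{dD}, we obtain
\begin{equation}\label{descent}
\delta(A,\Theta(A))^2\leq2D(A,\Theta(A))\leq2\big(\mathcal E(A)-\mathcal E(\Theta(A))\big).
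\end{equation}
This implies (ii), because $\Theta(A)\leq WA$ and $\mathcal E\geq0$.

For (iii), let $B_0=A$ and $B_{l+1}=\Theta(B_l)$. By induction $B_m\leq W^mA$. Put $d_l=\delta(B_l,B_{l+1})$ and $s_m=d_0+\dots+d_{m-1}$. Then $\sum_ld_l^2\leq2\mathcal E(A)$ by \eqref{descent}, and $\delta(A,W^mA)\leq s_m$ by Lemma \ref{dist}. The sequence $s_m$ is nondecreasing and $\sum_{2^i\leq m<2^{i+1}}m^{-2}\geq2^{-i-1}$. Hardy's inequality therefore yields
$$\sum_{i\geq0}2^{-i}s_{2^i}^2\leq2\sum_{m\geq1}\Big(\frac{s_m}m\Big)^2\leq8\sum_{l\geq0}d_l^2\leq16\,\mathcal E(A).\qedhere$$
\end{proof}

\subsection{Estimate for the maximal function}

\begin{proof}[Proof of Theorem \ref{weak}~(i)]
Choose an integer $K\geq1$ with $L\leq2^K$ and $K\lesssim\log(2L)$. We treat even and odd $n_k$ separately, writing $T^{2t+1}f=T^{2t}(Tf)$. The single term $Tf$ is handled by Chebyshev's inequality. It then suffices to consider $T^{2t}f$ with $f\geq0$ and $t\in\Lambda$, where $\Lambda$ is a set of positive integers such that $u-t\geq2^{-K}t$ whenever $t<u$ belong to $\Lambda$.

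Let $A_t=1+T^{2t}f$ and $h(t)=H(A_t)$. The function $h$ is nondecreasing, and $0\leq h\leq\|f\|_1$. Proposition \ref{energy}~(i) with $S=T^{t-s}$ gives
\begin{equation}\label{E1}
\tfrac12\delta(A_s,A_t)^2\leq D(A_s,A_t)\leq h(t)-h(s),\qquad s\leq t.
\end{equation}
Proposition \ref{energy}~(iii) with $S=T$, together with $H(TA_t)\leq h(t+1)$, gives
\begin{equation}\label{E2}
\sum_{i\geq0}2^{-i}\delta(A_t,A_{t+2^i})^2\leq16\,(h(t+1)-h(t)).
\end{equation}

Fix $N=2^n$ such that $V=\Lambda\cap[N,2N)$ is not empty. Put
$$m_N=h(4N)-h(N),\qquad\overline A_N=\frac1N\sum_{3N\leq t<4N}A_t,\qquad i_0=\max(0,n-K).$$
A given integer is congruent modulo $2^i$ to a proportion $2^{-i}$ of the elements of $\{0,\dots,N-1\}$, for each $i\leq n$. So by \eqref{E2} there is an integer $a$ with
\begin{equation}\label{shift}
\sum_{i_0\leq i<n}\ \sum_{\substack{N\leq s<3N\\ s\equiv a\ (\mathrm{mod}\ 2^i)}}\delta(A_s,A_{s+2^i})^2\leq16\,m_N.
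\end{equation}
Let $\pi_i(t)$ be the least integer $s\geq t$ with $s\equiv a$ modulo $2^i$. For $i\leq n$ set $G_i=\pi_i(V)\subset[N,3N)$. Note that $\pi_{i+1}\circ\pi_i=\pi_{i+1}$. We apply Lemma \ref{chain} to disjoint copies of the sets
$$V\longrightarrow G_{i_0}\longrightarrow G_{i_0+1}\longrightarrow\dots\longrightarrow G_n\longrightarrow\{*\},$$
where the map onto $G_i$ is $\pi_i$. We attach $A_t$ to the integer $t$ and $\overline A_N$ to $*$.

The points of $V$ are at distance at least $2^{i_0}$ from each other, so the intervals $[t,\pi_{i_0}(t)]$, $t\in V$, are disjoint. By \eqref{E1}, the first arrow contributes at most $(2m_N)^{1/2}$. For $s\in G_i$ we have $\pi_{i+1}(s)\in\{s,s+2^i\}$. There are at most $K$ intermediate arrows, so by \eqref{shift} and the Cauchy-Schwarz inequality they contribute at most $4(Km_N)^{1/2}$ in total. Finally, $G_n$ has at most two elements. For each of them $\delta(A_s,\overline A_N)^2\leq2m_N$, by \eqref{E1} and convexity.

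We obtain a common majorant $A$ of the $A_t$, $t\in V$, with $\delta(A,\overline A_N)^2\lesssim Km_N$. Lemma \ref{dist}~(iv) gives a projection $p_N$ such that
$$\tau(1-p_N)\lesssim Km_N\qquad\mbox{and}\qquad p_NA_tp_N\leq2p_N\overline A_Np_N,\quad t\in V.$$
Let $q_0$ be the projection given by Lemma \ref{yeadon} for $T^2$ and $f$. Then $q_0\overline A_Nq_0\leq5$ for every $N$. Put $q=q_0\wedge\bigwedge_Np_N$. Then $qT^{2t}(f)q\leq10$ for all $t\in\Lambda$. Since $\sum_Nm_N\leq2\|f\|_1$, we have $\tau(1-q)\lesssim K\|f\|_1$.
\end{proof}

\subsection{Estimate for the square function}

\begin{proof}[Proof of Theorem \ref{weak}~(ii)]
Let $f\geq0$ and $x_k=T^{2n_k}f-T^{2n_{k+1}}f$, with $k$ in a finite set. Given $\alpha>0$, put $\lambda=\alpha\sqrt K$, with $K$ as above. By part (i), there is a projection $q$ with $\tau(1-q)\lesssim K\|f\|_1/\lambda$ such that the operators $B_k=1+T^{2n_k}f/\lambda$ satisfy $qB_kq\leq2$. Let $X_k=B_{k+1}^{-1/2}B_kB_{k+1}^{-1/2}$ and $e_k=\chi_{(2,\infty)}(X_k)$. We have $x-1-\log x\geq\frac14\min(1,(x-1)^2)$ for $x>0$. So \eqref{E1}, applied to $f/\lambda$, gives
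$$\sum_k\Big(\tau(e_k)+\|(X_k-1)(1-e_k)\|_2^2\Big)\leq\frac{4\|f\|_1}\lambda.$$
Let $1-p_k$ be the range projection of $B_{k+1}^{1/2}e_k$, and let $p=q\wedge\bigwedge_kp_k$. Then $\tau(1-p)\lesssim K\|f\|_1/\lambda$. The operators $c_k=B_{k+1}^{1/2}p$ satisfy $\|c_k\|_\infty^2\leq2$ and $e_kc_k=0$. Hence
$$px_kp=\lambda\,c_k^*(X_k-1)(1-e_k)c_k\qquad\mbox{and}\qquad\sum_k\|px_kp\|_2^2\leq16\lambda\|f\|_1.$$
Let $g=\sum_k\varepsilon_k\otimes x_k$, and let $\widetilde\tau$ be the trace on $L_\infty(\Omega)\overline\otimes\M$. From $g=pgp+(1-p)g+pg(1-p)$ we get
$$\widetilde\tau\big(\chi_{(\alpha,\infty)}(|g|)\big)\leq2\tau(1-p)+\frac1{\alpha^2}\sum_k\|px_kp\|_2^2\lesssim\frac{\sqrt K\,\|f\|_1}\alpha.$$
The assertion follows from \eqref{khin}.
\end{proof}

\subsection{Conclusion}\label{approx}
The two proofs above use $A_t\in\PP$, that is, $f\in L_1(\M)\cap\M$. For a finite number of terms, part (ii) extends to $L_1(\M)$ by density. For part (i) we use the following standard compactness argument.

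\begin{lem}\label{limit}
Let $x_i$ and $x_{i,m}$ be positive elements of $L_1(\M)$ with $x_{i,m}\to x_i$ in $L_1(\M)$ as $m\to\infty$. Let $q_m$ be projections with $\tau(1-q_m)\leq c$. Suppose that for each $i$ we have $q_mx_{i,m}q_m\leq\lambda$ for all large $m$. Then there is a projection $q$ with $\tau(1-q)\leq2c$ and $qx_iq\leq4\lambda$ for all $i$.
\end{lem}

\begin{proof}
Let $y$ be the weak$^*$ limit of a subnet of $(q_m)$. Then $0\leq y\leq1$ and $\tau(1-y)\leq c$. By the Powers-St\o rmer inequality, $x_{i,m}^{1/2}\to x_i^{1/2}$ in $L_2(\M)$. So $x_{i,m}^{1/2}q_m\to x_i^{1/2}y$ weakly in $L_2(\M)$ along the subnet, and $\|x_i^{1/2}y\|_\infty\leq\sqrt\lambda$. Take $q=\chi_{[1/2,1]}(y)$.
\end{proof}

Applying the lemma to $T^{n_k}(f\chi_{[0,m]}(f))$ completes the proof of the estimates in Theorem \ref{weak}.

\begin{proof}[Proof of Corollary \ref{ball}]
Let $f\geq0$, and let $L$ be a power of $2$ with $d\leq L<2d$. Theorem \ref{weak}~(i) for $T=e^{2^{-m}\Delta}$ shows that the family $e^{t\Delta}$, $t\in2^{-m}\Lambda_L$, is of weak type $(1,1)$ with constant $O(\log(2d))$. These sets of times increase with $m$, so by Lemma \ref{limit} the same holds for their union. For every $t>0$ the union contains some $u\in[t,(1+1/d)t]$. Comparing kernels,
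$$e^{t\Delta}f\leq(u/t)^{d/2}e^{u\Delta}f\leq\sqrt e\,e^{u\Delta}f.$$
This proves the assertion for the heat semigroup. For $t=r^2/(2d)$, the heat kernel is at least $(d/(2\pi e))^{d/2}r^{-d}$ on the ball of radius $r$. By Stirling's formula, $M_rf\lesssim\sqrt d\,e^{t\Delta}f$, as in \cite{SS}.
\end{proof}

\section{Estimates near $L\log\log L$}

We work in a setting that also covers free groups. Let $T$ be a symmetric Markov operator. Let $S_n=m_n(T)$, $n\geq1$, be Markov operators, where the $m_n$ are real polynomials. We assume the following, with $\beta\in\{1,2\}$ and a constant $C_0$ on which the implicit constants may depend.
\begin{itemize}
\item[(A)] On $[-1,1]$ we have $m_n=\alpha\rho^n+\epsilon_n$, where $\alpha,\rho,\epsilon_n$ are real Borel functions with $|\alpha|\leq C_0$, $0\leq\rho\leq1$ and $|\epsilon_n|\leq C_03^{-n/4}$.
\item[(B)] For every power $L\geq2$ of $2$, the family $(S_n)_{n\in\Lambda_L}$ is of weak type $(1,1)$ with constant $C_0(\log L)^\beta$.
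\end{itemize}

\subsection{Reduction to sparse sets of times}

\begin{lem}\label{interp}
Assume \emph{(A)}. Let $r$ be a power of $2$, let $L=64r^2$, and let $0\leq f\in L_2(\M)$. There is a positive $z$ with $\|z\|_2\lesssim16^{-r}\|f\|_2$ such that for every $n\geq1$
$$S_nf\leq\sum_lc_lS_{\nu_l}f+z,$$
for finitely many $\nu_l\in\Lambda_L$ and $c_l\geq0$, depending on $n$, with $\sum_lc_l\leq3$.
\end{lem}

\begin{proof}
If $n\leq2L$, then $n\in\Lambda_L$. Otherwise let $N\geq L$ be the power of $2$ with $N\leq n<2N$. Put $h=2N/L$ and
$$\nu_l=h\lfloor n/h\rfloor+2rhl,\qquad-r\leq l\leq r.$$
These are multiples of $h$ in $[15N/16,33N/16]$, so they belong to $\Lambda_L$. Moreover $|n-\nu_l|\leq3N/32$.

Let $\gamma_l$ be the Lagrange coefficients for interpolation at $n$ from the nodes $\nu_l$. With $s=(n-\nu_0)/(2rh)\in[0,1/(2r))$, we have $\gamma_l=\prod_{i\neq l}\frac{s-i}{l-i}$. Now
$$\prod_{|i|\leq r}|s-i|\leq s\,(r!)^2\qquad\mbox{and}\qquad\prod_{i\neq l}|l-i|=(r+l)!\,(r-l)!\geq(r!)^2.$$
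Thus $|\gamma_0|\leq1$ and $|\gamma_l|\leq2s$ for $l\neq0$. It follows that $\sum_l|\gamma_l|\leq3$.

Let $\omega(\zeta)=\prod_l(\zeta-\nu_l)$, and let $\Gamma$ be the circle $\zeta_N(t)=N(\frac32+e^{2\pi it})$, $0\leq t\leq1$. The distance from $\Gamma$ to the nodes is at least $7N/16$, so $|\omega(n)/\omega(\zeta)|\leq4^{-2r-1}$ on $\Gamma$. Interpolation reproduces constants. Hermite's remainder formula therefore gives, for $0\leq\rho\leq1$ and with $0^\zeta=0$,
\begin{align*}
\rho^n-\sum_l\gamma_l\rho^{\nu_l}&=\frac1{2\pi i}\int_\Gamma\frac{\omega(n)}{\omega(\zeta)}\,\frac{\rho^\zeta-\rho^N}{\zeta-n}\,d\zeta\\
&=\int_0^1k_n(t)\big(\rho^{\zeta_N(t)}-\rho^N\big)\,dt,
\end{align*}
where $k_n$ does not depend on $\rho$ and $|k_n|\leq16^{-r}$.

Using the functional calculus of $T$ on $L_2(\M)$, define
$$z_1=16^{-r}\Big(\sum_N\int_0^1\big|[\alpha(\rho^{\zeta_N(t)}-\rho^N)](T)f\big|^2dt\Big)^{\frac12},\qquad z_2=\Big(\sum_{\nu\geq L/2}|\epsilon_\nu(T)f|^2\Big)^{\frac12},$$
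where $N$ runs over the powers of $2$. For $\rho=e^{-u}$ we have $|\rho^{\zeta_N(t)}-\rho^N|\lesssim\min(Nu,e^{-Nu/2})$. Hence $\|z_1\|_2\lesssim16^{-r}\|f\|_2$. Also $\|z_2\|_2\lesssim3^{-8r^2}\|f\|_2\leq16^{-r}\|f\|_2$.

The operator $x=[\alpha(\rho^n-\sum_l\gamma_l\rho^{\nu_l})](T)f$ is self-adjoint, and $x^2\leq z_1^2$ by the operator convexity of $|\cdot|^2$. So $x\leq|x|\leq z_1$. In the same way $\pm\epsilon_\nu(T)f\leq z_2$ for $\nu\geq L/2$. Consequently
$$S_nf\leq\sum_l\gamma_lS_{\nu_l}f+z_1+4z_2.$$
Since $S_{\nu_l}f\geq0$, we may take $c_l=\max(\gamma_l,0)$ and $z=z_1+4z_2$.
\end{proof}

\subsection{The maximal inequality}
The summation over levels in the next proof is an operator version of the Stein-Weiss lemma on adding weak type estimates \cite{SW}.

\begin{prop}\label{orlicz}
Assume \emph{(A)} and \emph{(B)}, and let $\tau(\Phi_\beta(|f|))<\infty$. For every $\lambda>0$ there is a projection $q$ with
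$$\sup_n\|qS_n(f)q\|_\infty\leq\lambda\qquad\mbox{and}\qquad\tau(1-q)\lesssim\tau(\Phi_\beta(|f|/\lambda)).$$
\end{prop}

\begin{proof}
Let $f\geq0$ and $\lambda=1$. Put $r_k=2^{2^k}$ and write $f=\sum_{k\geq0}f_k$ in $L_1(\M)$, where
$$f_0=f\chi_{[0,4]}(f),\qquad f_k=f\chi_{(2^{r_{k-1}},\,2^{r_k}]}(f)\quad(k\geq1).$$
For $k\geq1$ let $L_k=64r_k^2$ and $w_k=2^{\beta k}\|f_k\|_1$, and let $J_k$ be the least integer with $2^{J_k}\geq(k+1)^2$. If $t>2^{r_{k-1}}$, then $\ell_2(t)\gtrsim2^k$ and $\ell_4(t)\gtrsim J_k$. Therefore
\begin{equation}\label{sum}
\sum_{k\geq1}J_k^2w_k\lesssim\tau(\Phi_\beta(f)).
\end{equation}

Apply (B) to $f_k$ at the levels $2^{-j}$, $0\leq j\leq J_k$, and take successive intersections of the projections. Since $\log L_k\lesssim2^k$, we get $q_{k,0}\geq q_{k,1}\geq\dots\geq q_{k,J_k}$ with
$$\tau(1-q_{k,j})\lesssim2^jw_k\qquad\mbox{and}\qquad q_{k,j}S_\nu(f_k)q_{k,j}\leq2^{-j},\quad\nu\in\Lambda_{L_k}.$$
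Define
$$y_k=(J_k+1)\sum_{j<J_k}2^{-j}(q_{k,j}-q_{k,j+1}),\qquad\eta_k=(J_k+1)2^{-J_k}.$$
Then $\tau(y_k)\lesssim J_k^2w_k$ and $\sum_k\eta_k\lesssim1$. By \eqref{pinch}, $q_{k,0}S_\nu(f_k)q_{k,0}\leq y_k+\eta_k$ for $\nu\in\Lambda_{L_k}$. Let $z_k$ be given by Lemma \ref{interp} for $f_k$ and $r_k$. Then for every $n\geq1$
\begin{equation}\label{piece}
q_{k,0}S_n(f_k)q_{k,0}\leq3(y_k+\eta_k)+q_{k,0}z_kq_{k,0}.
\end{equation}
Put $y=\sum_ky_k$ and $z=\sum_kz_k$. Since $\|f_k\|_2^2\leq2^{r_k}\|f\|_1$, we have $\|z\|_2^2\lesssim\|f\|_1$. Let
$$q=\chi_{[0,1]}(y)\wedge\chi_{[0,1]}(z)\wedge\bigwedge_{k\geq1}q_{k,0}.$$
Chebyshev's inequality and \eqref{sum} give $\tau(1-q)\lesssim\tau(\Phi_\beta(f))$. Compress \eqref{piece} by $q$ and sum over $k$. As $S_nf_0\leq4$, we obtain $qS_n(f)q\leq8+3\sum_k\eta_k\lesssim1$ for all $n$.
\end{proof}

\subsection{Convergence}
Let $F$ be the orthogonal projection of $L_2(\M)$ onto the fixed points of $T^2$. It is the strong limit of $C_m=\frac1m\sum_{k<m}T^{2k}$, and it extends to a contraction on $L_1(\M)$.

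\begin{prop}\label{conv}
In addition to \emph{(A)} and \emph{(B)}, assume that $m_n(\pm1)=1$ and that $1-x^2\lesssim1-\rho(x)$ on $[-1,1]$. If $\tau(\Phi_\beta(|f|))<\infty$, then $S_nf\to Ff$ b.a.u.
\end{prop}

\begin{proof}
We may assume that $f$ is self-adjoint. Fix $\varepsilon,\lambda>0$. Let $b=f\chi_{[0,R]}(|f|)$ and write $f=g+u+v$, where
$$g=(b-C_mb)+Fb,\qquad u=f-b,\qquad v=C_mb-Fb.$$
Choose $R$ so large that $\tau(\Phi_\beta(|u|/\lambda))<\varepsilon$, and then $m$ so large that $\|v\|_2^2<\varepsilon\lambda^2$. In what follows, each assertion holds after compression by a projection whose complement has trace $\lesssim\varepsilon$.

By Proposition \ref{orlicz} and Chebyshev's inequality, $S_nu$ and $Fu$ are bounded by $\lambda$. Next, $Fv=0$. Split $v$ spectrally at $|v|=\lambda$ and apply Proposition \ref{orlicz} to the large part. Since $\Phi_\beta(t)\lesssim t^2$ for $t\geq1$, this shows that $S_nv$ is bounded by $2\lambda$.

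Finally, $S_nF=F$ and $b-C_mb\in(1-T^2)L_2(\M)$. Our assumptions imply that $\sum_n|(1-x^2)m_n(x)|^2$ is bounded on $[-1,1]$. Hence $\sum_n\|S_ng-Fg\|_2^2<\infty$. By Chebyshev's inequality, $S_ng-Fg$ is bounded by $\lambda$ for all large $n$.

Altogether, $\limsup_n\|q(S_nf-Ff)q\|_\infty\leq5\lambda$ for some $q$ with $\tau(1-q)\lesssim\varepsilon$. Apply this with $(2^{-j}\varepsilon,2^{-j})$ in place of $(\varepsilon,\lambda)$ and intersect the projections.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}~(i)]
The families $S_n=T^{2n}$ and $S_n=T^{2n+1}$ satisfy (A) with $\rho(x)=x^2$ and $\epsilon_n=0$. They satisfy (B) with $\beta=1$, by Theorem \ref{weak}~(i) applied to $f$ and to $Tf$. Proposition \ref{orlicz}, with Chebyshev's inequality for $Tf$, gives the maximal inequality. Proposition \ref{conv} applies to $T^{2n}$.
\end{proof}

\section{Spherical averages on free groups}

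In this section the constants may depend on the rank of the group. Let $\Sigma$ be the set of free generators and their inverses. Put $\kappa=|\Sigma|-1\geq3$, $b=1/\kappa$ and $a=1-b$.

\subsection{The non-backtracking operator}
We use the Markov operator and the identity \eqref{buf} on which Bufetov's proof \cite{B} is based. Equip $\widetilde\M=\ell_\infty(\Sigma)\otimes\M$ with the product of the uniform probability and $\tau$. Identify $\M$ with the constant functions on $\Sigma$. Define
$$(Qx)(s)=\frac1\kappa\sum_{s'\neq s}x(s'),\qquad(Ux)(s)=\pi(s)\big(x(s^{-1})\big),\qquad P=UQ.$$
Then $Q$ is a symmetric Markov operator, and $U$ is a trace preserving automorphism with $U^2=I$. For $f\in\M$ and $n\geq1$, $(P^nf)(s)$ is the average of $\pi(w)f$ over the reduced words of length $n$ beginning with $s$. So $\sigma_nf$ is the average of $(P^nf)(s)$ over $s\in\Sigma$.

We have $P^*P=Q^2=aQ+bI$ and $P^*U=Q=UP$. By induction,
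\begin{equation}\label{buf}
P^{*m}P^m=\sum_{i=0}^{m-1}ab^i\,UP^{2m-1-2i}+b^mI,\qquad m\geq1.
\end{equation}

\begin{prop}\label{freeweak}
Let $L=2^K$ with $K\geq1$. The family $(\sigma_{2n})_{n\in\Lambda_L}$ is of weak type $(1,1)$ with constant $O(K^2)$.
\end{prop}

\begin{proof}
By Lemma \ref{limit} we may take $0\leq f\in L_1(\M)\cap\M$. Let $\gamma(i)=ab^i$, a probability on the nonnegative integers, and let $\gamma^{*k}$ be its convolution powers. For $k,t\geq0$ put
$$A^k_t=1+\sum_{0\leq2l\leq t}\gamma^{*k}(l)P^{t-2l}f\in\widetilde\M,\qquad h_k(t)=H(A^k_t).$$
Then $A^0_t=1+P^tf$ and $PA^k_t\leq A^k_{t+1}$. Hence $h_k$ is nondecreasing, and $0\leq h_k\leq\|f\|_1$. By \eqref{buf},
$$P^{*m}P^mA^k_t\leq UA^{k+1}_{t+2m-1}+b^mA^k_t.$$
The first formula in \eqref{delta} shows that $\delta(A,B+\theta A)=(1-\theta)\delta(A,B/(1-\theta))$ for $0\leq\theta<1$. Proposition \ref{energy}~(ii) with $S=P^m$ therefore gives
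\begin{equation}\label{step}
\delta\Big(A^k_t,\frac1{1-b^m}UA^{k+1}_{t+2m-1}\Big)^2\leq5\,\big(h_k(t+m)-h_k(t)\big).
\end{equation}

Let $N$ be a power of $2$. Put $u_k=2^k\max(1,N/L)$, and define $J\leq K$ by $u_J=N$. The set $V_0=\{2n:n\in\Lambda_L\cap[N,2N)\}$ is an arithmetic progression with $2^J$ terms and step $2u_0$. Suppose that $k<J$ and that $V_k$ is a progression with $2^{J-k}$ terms and step $2u_k$. Divide it into consecutive pairs $\{t,t+2u_k\}$, and send both members of the pair to $t+4u_k-1$. The images form a progression $V_{k+1}$ of step $2u_{k+1}$. All these sets lie in $[2N,6N]$, and $V_J$ is a single point $t_*$. We attach to $t\in V_k$ the operator
$$\theta_kU^kA^k_t,\qquad\mbox{where}\quad\theta_k=\prod_{0\leq i<k}(1-b^{2^i})^{-1}\leq2.$$
We add a last vertex $*$, to which we attach
$$\overline A_N=\frac{3\theta_J}{2N}\sum_{m=1}^NU^{J+1}A^{J+1}_{t_*+2m-1}\leq3\,U^{J+1}\Big(1+\frac1N\sum_{0\leq s<8N}P^sf\Big).$$

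Let $m_{k,N}=h_k(8N)-h_k(2N)$. For the passage from $V_k$ to $V_{k+1}$, use \eqref{step} with $m=2u_k$ for the first member of each pair and with $m=u_k$ for the second. In both cases $m\geq2^k$, so $(1-b^m)^{-1}\leq\theta_{k+1}/\theta_k$. The corresponding intervals $(t,t+m)$, $t\in V_k$, are disjoint. So this passage contributes at most $(5m_{k,N})^{1/2}$ in Lemma \ref{chain}. By \eqref{step} and convexity, the passage from $t_*$ to $*$ contributes at most $(5m_{J,N})^{1/2}$.

Lemmas \ref{chain} and \ref{dist}~(iv) now give a projection $p_N\in\widetilde\M$ with $p_NA^0_tp_N\leq2p_N\overline A_Np_N$ for $t\in V_0$, whose complement has trace $\lesssim K\sum_{k=0}^Km_{k,N}$. Since $\sum_Nm_{k,N}\leq2\|f\|_1$ for each $k$, these traces add up to $O(K^2\|f\|_1)$.

Let $q_0$ be given by Lemma \ref{yeadon} for $P$ and $f$, and put $\widetilde q=q_0\wedge Uq_0\wedge\bigwedge_Np_N$. Then $\widetilde qP^{2n}(f)\widetilde q\lesssim1$ for $n\in\Lambda_L$. The projection $q=\bigwedge_{s\in\Sigma}\widetilde q(s)\in\M$ satisfies $q\sigma_{2n}(f)q\lesssim1$ for these $n$, and $\tau(1-q)\lesssim K^2\|f\|_1$.
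\end{proof}

\subsection{Proof of Theorem \ref{free}}
The operator $T=\sigma_1$ is a symmetric Markov operator, and
\begin{equation}\label{rec}
(\kappa+1)T\sigma_n=\kappa\sigma_{n+1}+\sigma_{n-1},\qquad n\geq1.
\end{equation}
So $\sigma_n=\phi_n(T)$ for real polynomials $\phi_n$ with $\phi_n(\pm1)=(\pm1)^n$. For $x\in[-1,1]$, let $z_1,z_2$ be the roots of $\kappa z^2-(\kappa+1)xz+1$, ordered so that $|z_2|\leq\kappa^{-1/2}\leq|z_1|\leq1$. Then
$$\phi_n(x)=z_2^n+(x-z_2)\sum_{j=0}^{n-1}z_1^jz_2^{n-1-j}.$$

If $|z_1|<\kappa^{-1/4}$, then $|\phi_{2n}(x)|\lesssim n\kappa^{-n/2}$, and we put $\alpha(x)=\rho(x)=0$. Otherwise the roots are real and $|z_1-z_2|\gtrsim1$. In this case we put $\alpha(x)=(x-z_2)/(z_1-z_2)$ and $\rho(x)=z_1^2$. Then $\phi_{2n}(x)=\alpha(x)\rho(x)^n+O(\kappa^{-n})$. Moreover $1-x^2\lesssim1-\rho(x)$, because $|x|=(\kappa|z_1|+|z_1|^{-1})/(\kappa+1)$.

Thus (A) holds for $S_n=\sigma_{2n}$ and for $S_n=\sigma_{2n}T$. Both families satisfy (B) with $\beta=2$, by Proposition \ref{freeweak}. For $f\geq0$, \eqref{rec} gives $\sigma_{2n+1}f\leq\frac43\sigma_{2n}Tf$. The maximal inequality follows from Proposition \ref{orlicz}, with Chebyshev's inequality for $\sigma_1f$. The convergence follows from Proposition \ref{conv}.\qed

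\section{Lower bounds}

As in the counterexamples of Ornstein \cite{O} and Tao \cite{T}, mass is stored on a set of small measure and released at prescribed times. In our version it feeds a source which moves at constant speed through a Cauchy random walk.

\begin{lem}\label{example}
For every $N\geq4$ there are a finite probability space, a symmetric Markov operator $T_N$ on it and a function $f_N\geq0$ with $\|f_N\|_1\leq1$ and $\|f_N\|_\infty\leq N^{2N}$, such that
$$\max_{1\leq n<N}T_N^{2n}f_N\geq\frac{\log N}{256}$$
on a set whose probability tends to $1$ as $N\to\infty$.
\end{lem}

\begin{proof}
For $n\geq1$ and $k\in\Z$ let
$$p_n(k)=\frac1{2\pi}\int_{-\pi}^\pi e^{-n|\theta|}e^{ik\theta}\,d\theta=\frac{n\,(1-(-1)^ke^{-n\pi})}{\pi(n^2+k^2)}.$$
These are symmetric probabilities on $\Z$, with $p_n=p_1^{*n}$ and $p_{2n}(n)\geq1/(8n)$.

Consider the following chain on $\Z/N\Z\times\{0,\dots,2N\}$. From $(y,l)$ it moves to $(y,\min(l+1,2N))$ with probability $1/N$. With the remaining probability it moves to $(y,l-1)$ if $l\geq1$, and to $(y+k,0)$, with $k$ distributed according to $p_1$, if $l=0$. The chain is reversible for the probability $\mu(y,l)=c(N-1)^{-l}$, where $c$ is a normalizing constant. The level $l=0$ has measure $Nc\geq1-1/(N-1)$. Let $T_N$ be the transition operator.

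Define $f_N(y,2y)=(N-1)^{2y}$ for $0\leq y<N$, and $f_N=0$ elsewhere. The measure $f_N\mu$ gives mass $c$ to each of these $N$ points, so $\|f_N\|_1\leq1$. By reversibility, $T_N^nf_N$ is the density with respect to $\mu$ of the image of $f_N\mu$ after $n$ steps.

Let $0\leq y<x<N$. A particle starting at $(y,2y)$ can descend to $(y,0)$ in $2y$ steps, and then spend $2(x-y)$ steps on the level $0$. Counting only such paths, we get
$$T_N^{2x}f_N(x,0)\geq\Big(1-\frac1N\Big)^{2x}\sum_{y=0}^{x-1}p_{2(x-y)}(x-y)\geq\frac1{16}\sum_{n=1}^x\frac1{8n}.$$
This is at least $(\log N)/256$ when $x\geq\sqrt N$.
\end{proof}

The times $2,4,\dots,2(N-1)$ satisfy the hypothesis of Theorem \ref{weak} with $L=N$. So the lemma proves the optimality statement in that theorem.

\begin{proof}[Proof of Theorem \ref{main}~(ii)]
For every $\eta>0$ there is $C_\eta$ with $\Psi(t)\leq t\,(C_\eta+\eta\,\ell_2(t))$ for all $t\geq0$. Since $\ell_2(N^{2N})\lesssim\log N$, the Luxemburg norm satisfies $\|f_N\|_\Psi=o(\log N)$. Choose $N_j\to\infty$ with $\|f_{N_j}\|_\Psi\leq4^{-j}\log N_j$ for $j\geq1$.

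On the product of the corresponding probability spaces, let $T$ be the transition operator of the chain whose coordinates move independently according to the $T_{N_j}$. It is a symmetric Markov operator. Put
$$f(\omega)=\sum_{j\geq1}\frac{2^j}{\log N_j}f_{N_j}(\omega_j).$$
Then $\|f\|_\Psi\leq1$, so $\int\Psi(f)\leq1$. By positivity and Lemma \ref{example}, $\sup_nT^{2n}f\geq2^j/256$ on a set whose probability tends to $1$ as $j\to\infty$. Hence the supremum is infinite almost everywhere.
\end{proof}

\end{document}
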